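\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\cu}[1]{[\![#1]\!]}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title{The thread problem with arbitrary multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider integral $n$-currents in $\R^{n+1}$ that minimize the sum of their mass and the mass of their boundary. With no restriction on the dimension or the multiplicities, the free boundary is shown to be real analytic outside a closed set of zero $(n-1)$-dimensional measure. This gives almost everywhere regularity for the non-degenerate thread problem in higher dimensions and for optimal integral flat norm decompositions in codimension two.
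\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Our subject is the regularity of area-minimizing hypersurfaces whose boundary is \textit{free} and carries an energy of its own. The model functional is
\begin{equation}\label{model}
\M(T)+\M(\partial T),
\end{equation}
where $T$ is an integral $n$-current in $\R^{n+1}$ and $\M$ is the mass. We call $T$ the \textit{film} and $\partial T$ the \textit{thread}. Both may have arbitrary integer multiplicities.

The problem originates in the experiment with a soap film spanned by a rigid wire and a flexible thread of given length. For parametrized surfaces in $\R^3$, existence was proved by H.W.~Alt \cite{Alt}, and the regularity of the thread was studied by J.C.C.~Nitsche \cite{Ni} and by U.~Dierkes, S.~Hildebrandt and H.~Lewy \cite{DHL}; see \cite{BHR} for recent work. K.~Ecker \cite{Ec} formulated the problem for integral currents of any dimension and began its existence and regularity theory.

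The functional \eqref{model} also governs the \textit{flat norm} of Federer and Fleming \cite{FF}. If a decomposition $B=A+\partial T$ minimizes $\M(A)+\M(T)$, then $T$ minimizes \eqref{model} away from $\spt B$. For boundaries of codimension one this is a perimeter problem (\cite{MV}, see also \cite{IKV}). Ours is the next case, that of codimension two. Energies of the same kind arise as limits of models for nematic colloids \cite{ACS}.

\smallskip

The thread of a minimizer has bounded mean curvature. Allard's theorem \cite{Al} therefore makes it a $\mathcal C^{1,\gamma}$ submanifold on a relatively \textit{open and dense} set, where the boundary regularity theorems of R.~Hardt and L.~Simon \cite{HS} and B.~White \cite{Wh} apply to the film. This says nothing about the measure of the remaining set. Indeed, an integral varifold with bounded mean curvature may be singular on a set of positive measure, where several sheets merge \cite[6.1]{Br}. Regularity theory at boundaries of higher multiplicity, both \cite{Wh} and its recent extension \cite{FR}, takes a smooth boundary as given. To the best of our knowledge, it has remained open for $n\ge3$ whether the thread is regular \textit{almost everywhere}.

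\smallskip

We answer this question affirmatively. Outside a closed $\HH^{n-1}$-null set, the thread is a real analytic submanifold with locally constant multiplicity, and the film lies in a single analytic minimal hypersurface (Theorem~\ref{main}). In addition, every minimizer is a sum of minimizers whose film and thread both have multiplicity one (Theorem~\ref{layers}). The consequences for the flat norm and for Ecker's problem are Corollaries~\ref{flat} and~\ref{thread}. In the latter we exclude the degenerate case of a thread that is itself stationary.

The Euler--Lagrange system of \eqref{model} is a boundary value problem of \textit{Venttsel type}: the film is minimal, and the mean curvature vector of the thread equals the conormal of the film. As in the linear theory of such problems (cf. the proof of \cite[Theorem~3.1]{ANPS}), we read the boundary condition as an autonomous elliptic equation, with the conormal as a bounded right-hand side. Together with U.~Menne's theorem \cite{Me}, this gives the thread a second-order expansion at almost every point. The expansion is accurate enough to let us collapse the sheets of the thread onto one submanifold and then move a single sheet. It follows that all sheets of the film have the same tangent plane (Theorem~\ref{cone}).

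We then follow the scheme of \cite{HS}: a height estimate and Hopf's boundary point argument force these sheets to coincide. The estimate has to be proved anew (Theorem~\ref{decay}), since our boundary is known only to lie in a cusp. Finally, a bound for the Riesz transform of the thread (Lemma~\ref{tube}) allows us to cut the film into layers of multiplicity one.

\smallskip

Section~\ref{sec2} contains the notation and the known results that we use. Section~\ref{sec3} describes the film near a typical point of the thread. The main theorems are proved in Section~\ref{sec4}, and Section~\ref{sec5} lists some questions left open.

\section{Auxiliary results}\label{sec2}

\subsection{Notation and conventions}
We fix $n\ge2$, put $m=n-1$, and follow the terminology of \cite{Si}. Further:

$x=(x',x'')=(x',t,z)\in\R^m\times\R\times\R$, and $\bar x=(x',t)$;

$P=\{x''=0\}$, $\Pi=\{z=0\}$ and $\Pi^\pm=\Pi\cap\{\pm t>0\}$, with $\Pi$ oriented so that $\partial\cu{\Pi^+}=\cu P$;

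$B_r(\xi)$ is the open ball in $\R^{n+1}$, and $B_r=B_r(0)$;

$\|R\|$ is the mass measure of a current $R$, and $R_r$ is the image of $R$ under $x\mapsto x/r$.

All currents are integer rectifiable. If two currents differ only in a compact set, the difference of their masses is computed in a relatively compact neighborhood of that set. We call $R'$ a \textit{piece} of $R$ if $\|R\|=\|R'\|+\|R-R'\|$. A piece of a mass-minimizing current is mass-minimizing. The letters $C,c$ denote positive constants, which may depend on the current and the point under study.

\subsection{Mass-minimizing hypersurfaces}
We use freely the compactness theorem \cite[34.5]{Si}: under local bounds for the masses and the boundary masses, a limit of mass-minimizing currents is mass-minimizing, and the mass measures converge. Away from the boundaries, the supports converge too.

\begin{prop}[{\cite[Section~37]{Si}}]\label{interior}
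Let $R$ be a mass-minimizing $n$-current without boundary in an open subset of $\R^{n+1}$.
\begin{enumerate}
\item Outside a closed set of dimension at most $n-7$, $R$ is an oriented analytic hypersurface with locally constant multiplicity.
\item Let the open set be $B_\rho(\xi)$ with $\xi\in\Pi$, and let $\spt R\subset\{|z|\le\varepsilon\rho\}$ with $\varepsilon\le\varepsilon_0(n)$. Then over $\Pi\cap B_{\rho/2}(\xi)$ the current $R$ is a finite sum, without cancellation, of graphs of solutions to the minimal surface equation. Any two graphs are disjoint or equal, and each solution satisfies $|\nabla u|+\rho|\nabla^2u|\le C(n)\varepsilon$.
\end{enumerate}
\end{prop}

\begin{prop}[\cite{HS}]\label{HS}
Let $R$ be a mass-minimizing $n$-current in an open subset of $\R^{n+1}$, with $\partial R=\cu\Gamma$ for an embedded $\mathcal C^{1,\gamma}$ submanifold $\Gamma$, $0<\gamma<1$. Near each point of $\Gamma$, either $R$ is a $\mathcal C^{1,\gamma'}$ hypersurface with boundary $\Gamma$ and multiplicity one, for some $\gamma'>0$, or $R$ is an oriented analytic hypersurface with multiplicities $p+1$ and $p\ge1$ on the two sides of $\Gamma$.
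\end{prop}

\subsection{Varifolds with bounded mean curvature}
Let $\sigma$ be the weight of an integral $m$-varifold with support $K$ and mean curvature $|H|\le1$. We write $\nabla^K$ and $\dv_K$ for the tangential operators and $\perp$ for the normal component. For $f\in\mathcal C^2$ we put $\Delta_Kf=\dv_K\nabla f+H\cdot\nabla f$.

By the monotonicity formula \cite[Section~17]{Si}, the density is at least $1$ at every point of $K$. In particular, $\sigma$ and $\HH^m\llcorner K$ have the same null sets. Moreover, for small $r$ and locally uniformly in $\xi$,
\begin{equation}\label{mono}
\sigma(B_r(\xi))\le Cr^m,\qquad
\int_{B_r(\xi)}\frac{|(x-\xi)^\perp|^2}{|x-\xi|^{m+2}}\,d\sigma\le C,
\end{equation}
and $\sigma(B_r(\xi))\ge cr^m$ if $\xi\in K$.

Let $r=|x-\xi|$, let $\phi(r)$ be a smooth function of $x$ with compact support, and put $\psi(r)=\int_r^\infty s\phi(s)\,ds$. The test field $f\phi\,(x-\xi)+\psi\nabla f$ gives
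\begin{equation}\label{identity}
\int f\Big(m\phi+r\phi'-\frac{\phi'}{r}|(x-\xi)^\perp|^2+\phi\,H\cdot(x-\xi)\Big)d\sigma
=-\int\psi\,\Delta_Kf\,d\sigma .
\end{equation}
The usual consequence is the mean value inequality
\begin{equation}\label{mean}
f(\xi)\le C\rho^{-m}\int_{B_\rho(\xi)}f\,d\sigma
\qquad\text{if } f\ge0,\ \Delta_Kf\ge0,\ \xi\in K .
\end{equation}
It holds for $\rho\le1$, and for all $\rho$ if $H=0$.

\begin{prop}[{\cite[Theorem~1]{Me}, \cite[5.8]{Br}}]\label{C2}
Countably many $m$-dimensional $\mathcal C^2$ submanifolds cover $\sigma$-almost all of $K$, and $H=H^\perp$ holds $\sigma$-almost everywhere.
\end{prop}

\subsection{A decomposition result}
The following device is due to White \cite{Wh}. We need it for currents that are not minimizing, so we recall the proof.

\begin{lemma}\label{white}
Let $R$ and $A$ be $n$-currents in a convex open subset of $\R^{n+1}$, with $\partial R=Q\,\partial A$ and $Q\in\mathbb N$. Then $R=\sum_{i=1}^QR^i$, where $\partial R^i=\partial A$ and $\|R\|=\sum_i\|R^i\|$.
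\end{lemma}

\begin{proof}
We have $R-QA=\partial\cu f$ with an integer-valued $f\in BV_{\rm loc}$. Put $f_i=\lfloor(f+i-1)/Q\rfloor$ and $R^i=A+\partial\cu{f_i}$. Since $\sum f_i=f$, the sum of the $R^i$ is $R$.

Orient a rectifiable set carrying all these currents. At almost every point of it, let $a$ be the multiplicity of $A$ and let $f^\pm$ be the traces of $f$. The multiplicity of $R$ is $Qa+f^--f^+$, while that of $R^i$ is
$$
\Big\lfloor\frac{Qa+f^-+i-1}{Q}\Big\rfloor-\Big\lfloor\frac{f^++i-1}{Q}\Big\rfloor .
$$
The latter is zero or has the sign of the former. Hence there is no cancellation.
\end{proof}

\section{The film near a typical point of the thread}\label{sec3}

The next definition covers both \eqref{model} and the constrained problem.

\begin{definition}\label{def}
Let $T$ be an $n$-current in an open set $U\subset\R^{n+1}$ whose boundary has locally finite mass. We call $T$ a \textit{minimizer} if there is a non-decreasing $\omega\colon\R\to(-\infty,+\infty]$, with $\omega(s)=s+o(s)$ as $s\to0$, such that
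\begin{equation}\label{M}
\M(T)-\M(T+S)\le\omega\big(\M(\partial T+\partial S)-\M(\partial T)\big)\tag{M}
\end{equation}
for every integral $n$-current $S$ with compact support in $U$.
\end{definition}

Until the end of the proof of Theorem~\ref{main}, $T$ is a minimizer, and
$$
\mu=\|T\|,\qquad\sigma=\|\partial T\|,\qquad K=\spt\partial T .
$$
Taking $\partial S=0$, we see that $T$ is mass-minimizing.

Let $X$ be a smooth field with compact support in $U$. Moving $T$ by its flow gives $\int\dv_TX\,d\mu+\int\dv_KX\,d\sigma=0$. We may also take for $S$ the current swept by $\partial T$ under the flow in time $s$. Its mass is at most $|s|\int|X|\,d\sigma+O(s^2)$, so $|\int\dv_KX\,d\sigma|\le\int|X|\,d\sigma$. Consequently,
\begin{equation}\label{EL}
\int\dv_TX\,d\mu=-\int\dv_KX\,d\sigma=\int H\cdot X\,d\sigma,\qquad|H|\le1 .
\end{equation}

We begin with the information contained in the equation of the thread alone. For a related statement in the $L^2$ sense, see \cite{Sch}.

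\begin{lemma}\label{good}
Let a point of $K$ lie outside a suitable $\sigma$-null set. After a rigid motion taking it to $0$, there are $Q\in\mathbb N$ and a quadratic form $q\colon\R^m\to\R^2$ with the following properties. As $r\to0$, we have $\partial T_r\to Q\cu P$, and $y=x''-q(x')$ satisfies
\begin{equation}\label{y}
\sup_{K\cap B_r}|y|=o(r^2),\qquad\int_{B_r}|\nabla^Ky|^2\,d\sigma=o(r^{m+2}).
\end{equation}
\end{lemma}

\begin{proof}
The convergence holds at almost every point by rectifiability. By Proposition~\ref{C2} we may also assume that $\sigma(B_r\setminus\Gamma_0)=o(r^m)$ for a $\mathcal C^2$ graph $\Gamma_0$ tangent to $P$ at $0$. Let $q$ be its Taylor polynomial of second order. Then $|\Delta_Ky|\le C$ near $0$.

For $\xi\in K\cap B_r$, apply \eqref{mean} to $(|y|^2+\tau^2)^{1/2}+C|x-\xi|^2$ with $\rho=\varepsilon r$, $0<\varepsilon\le1$, and let $\tau\to0$. Split the integral into its parts on and off $\Gamma_0$. For $F(r)=r^{-2}\sup_{K\cap B_r}|y|$ this yields
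$$
F(r)\le\varepsilon^{-m}\delta(r)\big(1+F(2r)\big)+C\varepsilon^2,\qquad\text{where }\delta(r)\to0 .
$$
The choice $\varepsilon=1$ shows, by iteration, that $F$ is bounded. Then $\limsup F\le C\varepsilon^2$ for every $\varepsilon$, which is the first claim in \eqref{y}.

The second claim follows by testing the equation of the thread with $\zeta^2\nabla|y|^2$, where $\zeta$ is a cut-off function for $B_r$ in $B_{2r}$:
$$
\int_{B_r}|\nabla^Ky|^2\,d\sigma\le C\int_{B_{2r}}\big(r^{-2}|y|^2+|y|\big)\,d\sigma=o(r^{m+2}).
$$
\end{proof}

Points with these properties will be called \textit{typical}. In the rest of this section, $0$ is a typical point.

\begin{thm}\label{cone}
After a rotation fixing $P$, there is an integer $k\ge0$ such that
$$
T_r\to(k+Q)\cu{\Pi^+}+k\cu{\Pi^-}\qquad\text{as }r\to0 .
$$
\end{thm}

\begin{proof}
\textit{Step 1.} Since $H$ is normal to $K$, we have $|x\cdot H|\le|x''|+C|x|\,|\nabla^Kx''|$. Thus \eqref{y} gives $\int_{B_r}|x\cdot H|\,d\sigma\le Cr^{m+2}=Cr^{n+1}$. Radial fields in \eqref{EL} now lead to
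$$
\frac{\mu(B_r)}{r^n}-\frac{\mu(B_s)}{s^n}\ge
\int_{B_r\setminus B_s}\frac{|x\wedge\vec T|^2}{|x|^{n+2}}\,d\mu-C(r-s),\qquad s<r .
$$
So $T$ has a finite density at $0$. Every sequence $r\to0$ has a subsequence along which $T_r$ converges to a mass-minimizing current $T_0$ with $\partial T_0=Q\cu P$ and $x\wedge\vec T_0=0$. By the homotopy formula, $T_0$ is a cone. We fix such a subsequence.

\medskip

\textit{Step 2.} We collapse the thread. Let $\Gamma_r$ be the graph of $rq$, and put $y_r=x''-rq(x')$. Take $\chi\in\mathcal C_0^\infty(B_3)$ equal to $1$ in $B_2$, and set $\Phi(x)=(x',x''-\chi y_r)$. By \eqref{y}, on $\spt\partial T_r\cap B_3$ we have $\sup|y_r|=o(r)$. Therefore the current $Z_r$ swept by $\partial T_r$ under the affine homotopy from the identity to $\Phi$ has mass $o(r)$.

Let $E$ and $E'$ be the differentials of $x''$ and $x''-\chi y_r$ along $\partial T_r$. The Gram matrix of $\Phi$ along $\partial T_r$ is $I+E'^*E'-E^*E$. Hence the Jacobian is at most $1+C|E'-E|(|E|+|E'|)$. In $L^2(\|\partial T_r\|\llcorner B_3)$, estimate \eqref{y} gives $E'-E=o(r)$ and $E=O(r)$. So the current $\widetilde T=T_r+Z_r$ satisfies
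\begin{equation}\label{collapse}
\M(\widetilde T)-\M(T_r)\le o(r),\qquad\M(\partial\widetilde T)-\M(\partial T_r)\le o(r^2).
\end{equation}
In $B_1$, the cycle $\partial\widetilde T=\Phi_\#\partial T_r$ is carried by $\Gamma_r$ and tends to $Q\cu P$. By the constancy theorem, it equals $Q\cu{\Gamma_r}$ for small $r$.

\medskip

\textit{Step 3.} Lemma~\ref{white} splits $\widetilde T$ in $B_1$ into pieces $\widetilde T^i$, $1\le i\le Q$, with boundary $\cu{\Gamma_r}$. Along a subsequence, $\widetilde T^i\to T_0^i$. Since $\|\widetilde T\|\to\|T_0\|$, lower semicontinuity forces $\|\widetilde T^i\|\to\|T_0^i\|$ and $\sum\|T_0^i\|=\|T_0\|$. By Reshetnyak's continuity theorem, the associated varifolds converge as well.

Each $T_0^i$ is a piece of $T_0$ with boundary $\cu P$. Hence it is a mass-minimizing cone in $B_1$. By Proposition~\ref{HS}, it is a half-hyperplane $P+\R_+\eta_i$, with $\eta_i\perp P$ and $|\eta_i|=1$, plus a non-negative multiple of the hyperplane containing it.

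\medskip

\textit{Step 4.} Fix $i$, $\tau\in\R$ and $X\in\mathcal C_0^\infty(B_1;\R^{n+1})$. Move $\widetilde T^i$ by the map $x\mapsto x+\tau rX(x)$, keeping the other pieces at rest. The mass of the film increases by at most
$$
-\tau r\int_P\eta_i\cdot X\,d\HH^m+o(r).
$$
The mean curvature vector of $\Gamma_r$ is $rH_0+O(r^2)$, where $H_0=(0,\Delta q)$. So the mass of the thread increases by at most
$$
r^2\Big(-\tau\int_PH_0\cdot X\,d\HH^m+C\tau^2+o(1)\Big).
$$
The current $T_r$ satisfies \eqref{M} with $r^{-n}\omega(r^ms)$ in place of $\omega(s)$. We take \eqref{collapse} into account, divide by $r$, and pass to the limit:
$$
0\le-\tau\int_P(\eta_i+H_0)\cdot X\,d\HH^m+C\tau^2 .
$$
Since $\tau$ and $X$ are arbitrary, $\eta_i=-H_0$ for all $i$. This direction does not depend on the subsequence, and we take it as the $t$-axis. Then $T_0$ has the stated form, and $k$ is determined by the density.
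\end{proof}

Next we show that the film approaches its tangent plane at a definite rate.

\begin{thm}\label{decay}
Let $\alpha=1/4$. Then $|z|\le C|x|^{1+\alpha}$ on $\spt T$ near $0$.
\end{thm}

\begin{proof}
\textit{Step 1.} In a small box $V=\{|x'|<r_0,\ |x''|<r_0\}$, the set $K$ lies in the cusp
$$
\CN=\{|x''|\le C_0|x'|^2\},\qquad C_0r_0\le1/2 .
$$
If $k\ge1$, put $R=T$ and $N=k+Q$.

If $k=0$, let $Z$ be the current swept by $\partial T$ under the homotopy $(x',(1-s)x'')$, $0\le s\le1$. It is supported in $\CN$ and satisfies $\|Z\|(B_r)\le Cr^{n+1}$. By the constancy theorem, $\partial(T+Z)=Q\cu P$ in $V$. Let $R$ be any of the $Q$ pieces of $T+Z$ given by Lemma~\ref{white}, and put $N=1$. Every limit of $R_r$ is carried by $\overline{\Pi^+}$ and has boundary $\cu P$, so it equals $\cu{\Pi^+}$.

In both cases, $R$ is a piece of $T$ without boundary in $V\setminus\CN$, and
$$
R_r\to N\cu{\Pi^+}+k\cu{\Pi^-},\qquad N>k .
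$$
It suffices to prove the estimate on $\spt R$.

\medskip

\textit{Step 2.} We introduce blow-ups. Let $r_l\to0$ and $h_l\to0$, with $r_l=o(h_l^2)$. Let $R^l$ be the image of $R_{r_l}$ under a rotation that fixes $P$ and tends to the identity. Suppose that
$$
\limsup_{l\to\infty}\ \sup_{\spt R^l\cap B_\rho}|z|/h_l<\infty\qquad\text{for every }\rho .
$$
By Proposition~\ref{interior} and Theorem~\ref{cone}, over compact subsets of $\Pi^+$ and $\Pi^-$ the current $R^l$ consists, in any fixed ball, of $N$ and $k$ positively oriented ordered graphs $u^\pm_{l,j}$, respectively. Along a subsequence, $u_{l,j}^\pm/h_l$ converge locally smoothly to harmonic functions
$$
u_1^+\le\dots\le u_N^+\ \text{ in }\Pi^+,\qquad u_1^-\le\dots\le u_k^-\ \text{ in }\Pi^- ,
$$
which are bounded on bounded sets. We call this collection a \textit{blow-up}, and claim that it has the following properties:
\begin{itemize}
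\item[(a)] $\limsup_l\sup_{\spt R^l\cap B_\rho(\xi)}|z|/h_l\le C\max_{j,\pm}\sup_{B_{3\rho}(\xi)}|u_j^\pm|$ for $\xi\in P$ and $\rho>0$.
\item[(b)] Each $u_j^\pm$ is of class $W^{1,2}$ in every half-ball. Almost everywhere on $P$, the list of traces $(u_j^+)$ consists of the list $(u_j^-)$ and $N-k$ zeros.
\item[(c)] If $u_j^\pm=a_j^\pm t$ for all $j$, then all the slopes $a_j^\pm$ are equal.
\end{itemize}

\medskip

\textit{Step 3.} We prove (a) and (b). In a fixed ball, the rescaled cusp lies in $\{|x''|\le\varepsilon_l/2\}$, where $\varepsilon_l=Cr_l=o(h_l^2)$. The convex function $v=(|z|-\varepsilon_l)_+$ vanishes near the cusp, and $R^l$ is stationary off the cusp. Hence $v$ is weakly subharmonic on $R^l$. It satisfies the $n$-dimensional version of \eqref{mean}, as well as the Caccioppoli estimate
\begin{equation}\label{cacc}
\int_{B_\rho}|\nabla v|^2\,d\|R^l\|\le C(\rho)h_l^2 .
\end{equation}
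Here and in the next step, gradients on $R^l$ are tangential. Moreover, within a fixed ball,
\begin{equation}\label{strip}
\limsup_{l\to\infty}\|R^l\|(\{|t|\le\delta\})\le C\delta .
\end{equation}
Since $v/h_l$ is bounded, \eqref{strip} allows us to pass to the limit in its integral, and the mean value inequality gives (a). Estimate \eqref{cacc} gives the $W^{1,2}$ bound in (b).

Fix $\vartheta\in\mathcal C_0^\infty(-2,2)$ with $0\le\vartheta\le1$ and $\vartheta=1$ on $[-1,1]$. Let $\zeta\in\mathcal C^\infty_0(\R^m)$, and let $f\in\mathcal C^\infty(\R)$ vanish near $0$. The form
$$
f(z/h_l)\,\zeta(x')\,\vartheta(t/\delta)\,dx_1\wedge\dots\wedge dx_m ,
$$
cut off for $|z|\ge1$, vanishes near $\spt\partial R^l$. So $R^l$ annihilates its differential. By \eqref{cacc} and \eqref{strip}, the term containing $dz$ contributes at most $C\sqrt\delta$ in the limit. The term containing $dt$ lives where $R^l$ is a sum of graphs. Letting $l\to\infty$ and then $\delta\to0$, we obtain
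$$
\int_P\zeta\Big(\sum_{j=1}^Nf(u_j^+)-\sum_{j=1}^kf(u_j^-)\Big)d\HH^m=0 .
$$
A suitable countable family of functions $f$ shows that the non-zero traces on the two sides agree, counting repetitions. This proves (b).

\medskip

\textit{Step 4.} We prove (c). There is nothing to show when $k=0$. So let $k\ge1$, in which case $R=T$. We fix $i,j$ and prove that $a_i^+=a_j^-$.

Let $0<\delta<1/4$. By (a), for large $l$ we have $|z|\le C\delta h_l$ on the part of $\spt R^l$ in $\{|x'|\le3,\ |t|\le3\delta,\ |z|\le1\}$. Test the rescaled identity \eqref{EL} with $ze_{n+1}$ times the square of a cut-off function for this strip. The thread contributes $O(\varepsilon_l)$, whence
\begin{equation}\label{tilt}
\int_{\{|x'|\le2,\ |t|\le2\delta,\ |z|\le1\}}\big(|\nabla z|^2+\delta^{-2}z^2\big)\,d\|R^l\|\le C\delta h_l^2+o(h_l^2).
\end{equation}

Put $\chi=\zeta(x')\vartheta(t/\delta)$, where $0\le\zeta\le1$, $\zeta=1$ for $|x'|\le1$, and $\zeta=0$ for $|x'|\ge2$. Let $\widehat R$ be the image of $R^l$ under a map that equals $(\bar x,(1-\chi)z)$ for $|z|\le1/2$ and is the identity for $|z|\ge1$ and wherever $\chi=0$. Its Jacobian on the part of $R^l$ that moves is at most $1+|\nabla((1-\chi)z)|^2$. By \eqref{tilt},
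$$
\M(\widehat R)-\M(R^l)\le C\delta h_l^2+o(h_l^2).
$$
The boundary has moved by at most $\varepsilon_l$. We can restore it by adding a current of mass $O(\varepsilon_l)$.

In $\Omega=\{|x'|<1,\ |t|<1\}$, define $U_l$ as $(1-\chi)u_{l,i}^+$ for $t>\delta$, as $(1-\chi)u_{l,j}^-$ for $t<-\delta$, and as zero in between. Over $\Omega\cap\{|t|<\delta\}$ the current $\widehat R$ lies in $\Pi$. By the constancy theorem, its multiplicity there is $N$ for $t>\varepsilon_l$ and $k$ for $t<-\varepsilon_l$. Thus the graph of $U_l$ is a piece of $\widehat R$, apart from a portion of area $O(\varepsilon_l)$.

Subtract this graph and add the graph of $U_l+h_l\varphi$, where $\varphi\in\mathcal C_0^\infty(\Omega)$. Compare the result, with its boundary restored, to the mass-minimizing current $R^l$. Dividing by $h_l^2$, and letting $l\to\infty$ and then $\delta\to0$, we find
$$
0\le\int_\Omega\Big(\nabla U_0\cdot\nabla\varphi+\frac12|\nabla\varphi|^2\Big)d\bar x,
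\qquad U_0=\begin{cases}a_i^+t,&t\ge0,\\ a_j^-t,&t<0.\end{cases}
$$
Since $\varphi$ is arbitrary, $U_0$ is harmonic. Hence $a_i^+=a_j^-$.

\medskip

\textit{Step 5.} Define
$$
e(r)=\min_L\ \sup_{x\in\spt R\cap B_r}r^{-1}\dist(x,L),
$$
where $L$ runs over the hyperplanes containing $P$, and let $L_r$ attain the minimum. Then $e(r)\to0$ and $L_r\to\Pi$. For small $r$, the support of $R$ contains a point of $B_{r/2}$ at distance at least $r/4$ from $P$. So the angle between $L_r$ and $L_{r/2}$ is at most $Ce(r)$. By summation, the theorem follows once we know that $e(r)\le Cr^\alpha$.

Suppose that this fails. Then there are dyadic radii $s_l\to0$ at which $e(r)r^{-\alpha}$ tends to infinity and is no smaller than at any larger dyadic radius. Let $r_l$ maximize $e$ among the dyadic radii not exceeding $s_l$, and put $h_l=e(r_l)$. Then $h_lr_l^{-\alpha}\to\infty$, so $r_l=o(h_l^2)$. Furthermore,
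\begin{equation}\label{select}
e(\rho r_l)\le C\max\{1,\rho^\alpha\}\,h_l\qquad\text{whenever }0<\rho r_l\le r_0/2 .
\end{equation}
Rotate $L_{r_l}$ to $\Pi$. Summing the angles again, we get a blow-up with
\begin{equation}\label{growth}
|u_j^\pm(\bar x)|\le C(1+|\bar x|)^{1+\alpha}.
\end{equation}
By \eqref{select} with $\rho\le1$, the function $w=u_N^+-u_1^+\ge0$ satisfies $w\le C|\bar x|$ near $0$.

We make one observation about any blow-up that satisfies \eqref{growth}: \textit{if $u_N^+-u_1^+$ has zero trace, then all $u_j^\pm$ equal one function $at$.} Indeed, all the traces vanish by (b), because $N>k$. Odd reflection and Liouville's theorem give $u_j^\pm=a_j^\pm t$, and (c) applies.

Assume first that $w\not\equiv0$. As a non-negative harmonic function in a half-space, it has the form
$$
w(\bar x)=c_0t+\int_P\frac{t}{|\bar x-\xi|^n}\,d\lambda(\xi),\qquad c_0\ge0,\quad\lambda\ge0 .
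$$
The bound $w(0,t)\le Ct$ shows that $c_1=c_0+\int|\xi|^{-n}d\lambda$ is finite, and clearly $c_1>0$. By dominated convergence, $w(\rho\bar x)/\rho\to c_1t$ locally uniformly in $\Pi^+$ as $\rho\to0$.

Now form a blow-up from the radii $\rho_lr_l$ and the same $h_l$, rotating $L_{\rho_lr_l}$ to $\Pi$. For $\rho_l\le1$, estimate \eqref{select} remains valid with $\rho_lr_l$ in place of $r_l$, and so does \eqref{growth}. A rotation through an angle $O(h_l)$ adds the same linear function to all the graphs, up to $o(h_l)$. Therefore, if $\rho_l\to0$ slowly enough, the new blow-up satisfies $u_N^+-u_1^+=c_1t$. This contradicts the observation.

Hence $w\equiv0$, and by the observation all $u_j^\pm$ equal $at$. A further rotation, taking $\{z=ah_lt\}$ to $\Pi$, produces the zero blow-up. Then (a) gives $e(r_l)=o(h_l)$, contrary to the choice of $h_l$.
\end{proof}

This rate is sufficient for a boundary point argument. Put $\beta=\alpha/3$ and
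$$
D^\pm=\big\{\bar x\colon\ |\bar x|<r_1,\ \pm t>|\bar x|^{1+\beta}\big\}.
$$

\begin{thm}\label{hopf}
If $r_1$ is small, then in $\{|z|<r_1\}$ the current $T$ is a single smooth graph of multiplicity $k+Q$ over $D^+$, and a single smooth graph of multiplicity $k$ over $D^-$. The latter is absent if $k=0$.
\end{thm}

\begin{proof}
We treat $D^+$; the argument for $D^-$ is the same. For $\bar x\in D^+$, the ball $B_{t/2}((\bar x,0))$ misses $\CN$. Theorem~\ref{decay} lets us apply Proposition~\ref{interior} in this ball with $\varepsilon=C|\bar x|^{2\beta}$. So over the convex set $D^+$, the current $T$ consists of graphs $u_1\le\dots\le u_p$ with
$$
|u_j|\le C|\bar x|^{1+\alpha},\qquad|\nabla u_j|\le C|\bar x|^{2\beta},\qquad|\nabla^2u_j|\le C|\bar x|^{\beta-1}.
$$
By Theorem~\ref{cone}, $p=k+Q$ and all the graphs are positively oriented.

Subtracting the minimal surface equations, we see that $w=u_p-u_1\ge0$ solves
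$$
\mathcal Lw:=a^{ij}D_iD_jw+b^iD_iw=0,\qquad
|a^{ij}-\delta^{ij}|\le C|\bar x|^{4\beta},\quad|b^i|\le C|\bar x|^{3\beta-1}.
$$
Suppose that $w\not\equiv0$, so that $w>0$ in $D^+$. Consider the barrier
$$
\psi=t-2|\bar x|^{1+\beta}+At^{1+\beta},\qquad A\ge2,
$$
in $G=\{t>0,\ \psi>0,\ |\bar x|<r_2\}$, where $r_2<r_1$ and $Ar_2^\beta\le1/2$. In $\overline G$ we have $t\ge\frac43|\bar x|^{1+\beta}$, so $\overline G\subset D^+\cup\{0\}$. Also,
$$
\mathcal L\psi\ge cAt^{\beta-1}-C|\bar x|^{\beta-1}\quad\text{in }G,
$$
with $c$ and $C$ independent of $A$. Since $t\le|\bar x|$, we have $\mathcal L\psi>0$ for large $A$.

For small $\kappa>0$ we have $w\ge\kappa\psi$ on $\partial G$, and hence in $G$. In particular, $w(0,t)\ge\kappa t$. This is incompatible with $w\le C|\bar x|^{1+\alpha}$.
\end{proof}

\section{The regularity of the thread}\label{sec4}

Theorem~\ref{hopf} says nothing about the region between $D^+$ and $D^-$, where the thread lies. To reach it, we combine the information from all typical points. This requires an estimate that holds near the exceptional points as well.

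\begin{lemma}\label{tube}
For every compact $W\subset U$ and all small $\rho$,
$$
\mu\big(W\cap\{\dist(\cdot,K)<\rho\}\big)\le C\rho .
$$
\end{lemma}

\begin{proof}
Let $0\le\zeta\in\mathcal C_0^\infty(U)$ equal $1$ on $W$, and let $d>0$ be small compared with $\dist(\spt\zeta,\partial U)$. Take a smooth non-increasing $\chi$ with $\chi=1$ on $[0,d/2]$ and $\chi=0$ on $[d,\infty)$. For $\rho<d/4$, put
$$
\phi(r)=(r^2+\rho^2)^{-n/2}\chi(r),\qquad X(\xi)=\int\phi(|\xi-x|)(\xi-x)\,d\sigma(x).
$$
Uniformly in $\rho$, we have
\begin{equation}\label{kernel}
n\phi+r\phi'=n\rho^2(r^2+\rho^2)^{-n/2-1}\chi+O(1).
\end{equation}

We claim that $|X|\le C$ on $\spt\zeta$, with $C$ independent of $\rho$. Apply \eqref{identity} to $f=(x-\xi)\cdot e$ with $|e|=1$, so that $|\Delta_Kf|\le1$. Since $m\phi+r\phi'=-\phi+(n\phi+r\phi')$, we get
$$
|X(\xi)\cdot e|\le C\int_{B_d(\xi)}\Big(\frac{\rho^2r}{(r^2+\rho^2)^{n/2+1}}
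+\frac{|(x-\xi)^\perp|^2}{r^{m+2}}+r^{1/2-m}\Big)d\sigma .
$$
The last term accounts for $\psi$, for $r^2\phi$, and for the remainder in \eqref{kernel}. All three integrals are bounded by \eqref{mono}, and the claim follows.

As $\phi'\le0$, the divergence of $X$ along any hyperplane is at least $\int(n\phi+r\phi')\,d\sigma$. By \eqref{kernel},
$$
\dv_TX(\xi)\ge c\rho^{-n}\sigma(B_{2\rho}(\xi))-C .
$$
The first term on the right is at least $c/\rho$ where $\dist(\xi,K)<\rho$. On the other hand, \eqref{EL} with the field $\zeta X$ gives $\int\zeta\dv_TX\,d\mu\le C$. This proves the lemma.
\end{proof}

Let $\theta$ be the multiplicity of $T$ on its regular part in $U\setminus K$. For $j\in\mathbb N$, the \textit{layer} $T^{(j)}$ is the set $\{\theta\ge j\}$, taken with multiplicity one and with the orientation of $T$. Evidently $T=\sum T^{(j)}$ and $\|T\|=\sum\|T^{(j)}\|$.

\begin{thm}\label{layers}
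Each layer is a minimizer whose boundary has multiplicity one, and $\|\partial T\|=\sum_j\|\partial T^{(j)}\|$.
\end{thm}

\begin{proof}
Since $\theta$ is locally constant, $T^{(j)}$ has no boundary off $K$ and the interior singular set. A compact part of the interior singular set can be covered by balls with $\sum r_i^{n-1}$ arbitrarily small, and $\mu(B_r(\xi))\le Cr^n$ near it. Cutting off in these balls shows that $\spt\partial T^{(j)}\subset K$.

Let $\zeta_\rho$ equal $1$ near $K$, vanish where $\dist(\cdot,K)\ge\rho$, and satisfy $0\le\zeta_\rho\le1$ and $|\nabla\zeta_\rho|\le C/\rho$. For an $m$-form $\varphi$ supported in a compact set $W$,
$$
\partial T^{(j)}(\varphi)=T^{(j)}(d\zeta_\rho\wedge\varphi)+T^{(j)}(\zeta_\rho\,d\varphi).
$$
Letting $\rho\to0$ and using Lemma~\ref{tube}, we get $|\partial T^{(j)}(\varphi)|\le C\sup|\varphi|$. By the boundary rectifiability theorem, $\partial T^{(j)}$ is the set $K$, oriented as $\partial T$, with some multiplicity $\theta_j\in\mathbb Z$.

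Almost every typical point is a Lebesgue point of all these currents. There, $\partial T_r^{(j)}\to\theta_j(0)\cu P$, and $\|\partial T^{(j)}\|$ has density $|\theta_j(0)|$. The part of $T$ in $B_r$ that does not lie over $D^+\cup D^-$ has mass $o(r^n)$. So by Theorem~\ref{hopf},
\begin{equation}\label{limits}
T_r^{(j)}\to
\begin{cases}
\cu\Pi,&j\le k,\\
\cu{\Pi^+},&k<j\le k+Q,\\
0,&j>k+Q .
\end{cases}
\end{equation}
Hence $\theta_j(0)=1$ for $k<j\le k+Q$, and $\theta_j(0)=0$ otherwise. This proves both assertions on the boundaries.

Thus $T^{(j)}$ is a piece of $T$, and $\partial T^{(j)}$ is a piece of $\partial T$. By the triangle inequality,
\begin{align*}
\M(T^{(j)})-\M(T^{(j)}+S)&\le\M(T)-\M(T+S),\\
\M(\partial T+\partial S)-\M(\partial T)&\le\M(\partial T^{(j)}+\partial S)-\M(\partial T^{(j)}).
\end{align*}
Since $\omega$ is non-decreasing, $T^{(j)}$ inherits \eqref{M}.
\end{proof}

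\begin{definition}
A point of $K$ is \textit{regular} if, in some neighborhood of it,
$$
T=(k+Q)\cu{\Sigma^+}+k\cu{\Sigma^-},\qquad\partial T=Q\cu\Gamma ,
$$
with integers $Q\ge1$ and $k\ge0$. Here $\Sigma$ is an embedded oriented real analytic minimal hypersurface, divided into two parts $\Sigma^\pm$ by a real analytic hypersurface $\Gamma\subset\Sigma$. The remaining points of $K$ are \textit{singular}.
\end{definition}

\begin{thm}\label{main}
Let $n\ge2$, and let $T$ be a minimizer in $U\subset\R^{n+1}$. Then the singular points form a relatively closed set of zero $\HH^{n-1}$-measure. At regular points, the mean curvature vector of $\Gamma$ is the outer unit conormal of $\Sigma^+$.
\end{thm}

\begin{proof}
The regular set is relatively open in $K$, and the last assertion follows from \eqref{EL}. It remains to show that the origin is regular whenever it is one of the points considered in \eqref{limits}.

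\medskip

\textit{Step 1.} Each layer is a minimizer, so $\|\partial T^{(j)}\|$ has density at least $1$ everywhere on its support. Hence $0\notin\spt\partial T^{(j)}$ unless $k<j\le k+Q$.

By \eqref{limits} and interior monotonicity, $T^{(k+Q+1)}$ vanishes near $0$. The higher layers vanish in the same neighborhood, because the layers are nested. For $j\le k$, Proposition~\ref{interior} shows that $T^{(j)}$ is an analytic graph over a neighborhood of $0$ in $\Pi$.

Let $k<j\le k+Q$. The boundary of $T^{(j)}$ has bounded mean curvature and density $1$ at $0$. By Allard's theorem \cite[24.2]{Si}, near $0$ it is a $\mathcal C^{1,\gamma}$ submanifold $\Gamma_j$ with multiplicity one. The second alternative in Proposition~\ref{HS} is impossible for a layer. So, after decreasing $\gamma$ if necessary, $T^{(j)}$ is the graph of a function $u\in\mathcal C^{1,\gamma}$ over $\{t\ge g_j(x')\}$. Here $g_j\in\mathcal C^{1,\gamma}$, and both $u$ and $g_j$ vanish at $0$ together with their gradients.

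\medskip

\textit{Step 2.} We show that $u$ and $g=g_j$ are analytic. Parametrize $\Gamma_j$ by $F=(x',g,u(x',g))$, and let $\nu$ be the outer unit conormal of the graph of $u$. Identity \eqref{EL} for the layer reads, in the weak sense,
\begin{equation}\label{venttsel}
\Delta_{\Gamma_j}F=\nu .
\end{equation}
We regard this as an elliptic system on $\Gamma_j$ with a known right-hand side. If $u,g\in\mathcal C^{l,\gamma}$, then $\nu\in\mathcal C^{l-1,\gamma}$, and \eqref{venttsel} gives $F\in\mathcal C^{l+1,\gamma}$. Schauder theory for the Dirichlet problem \cite[Section~6.4]{GT} then gives $u\in\mathcal C^{l+1,\gamma}$. By induction, $u$ and $g$ are smooth.

Following \cite{KNS}, we pass to a system in a fixed domain. Let $G(x',s)$ be harmonic in a small half-ball $\{s>0\}$, with $G(x',0)=g(x')$. Adding a multiple of $s$, we may assume that $D_sG(0)=1$. Put $v=u(x',G)$. The Laplace equation for $G$ and the minimal surface equation for $(x',G,v)$ form an analytic system for $(G,v)$. The last two components of \eqref{venttsel} are analytic boundary conditions on $\{s=0\}$.

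At the origin, the principal part of the linearization is $(\Delta\dot G,\Delta\dot v)$ inside and $(\Delta_{x'}\dot G,\Delta_{x'}\dot v)$ on the boundary. The boundary operator multiplies the decaying solution $e^{i\xi\cdot x'-|\xi|s}$ by $-|\xi|^2\ne0$. So the complementing condition holds. By Morrey's theorem \cite[Sections~6.7--6.8]{Mo}, a smooth solution of an analytic elliptic system with analytic complementing boundary conditions is analytic up to the flat boundary. Hence $g$ is analytic, and $u$ extends analytically to a neighborhood of $0$.

\medskip

\textit{Step 3.} Near $0$, each layer with $j\le k+Q$ now lies in an analytic minimal graph. By Theorem~\ref{hopf}, these graphs agree over $D^+$. So they are one hypersurface $\Sigma$.

Since the layers are nested, $g_{k+1}\le\dots\le g_{k+Q}$, with equality at $0$. By \eqref{venttsel}, each $\Gamma_j$ has mean curvature $1$ in $\Sigma$ with respect to $\nu$. Thus the $g_j$ solve the same scalar elliptic equation, and they coincide by the strong maximum principle. Summing the layers, we conclude that $0$ is regular.
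\end{proof}

We return to the two problems described in the Introduction. In both, $B$ is an integral $(n-1)$-current with compact support in $\R^{n+1}$, and $U=\R^{n+1}\setminus\spt B$.

\begin{cor}\label{flat}
Let $\lambda>0$, and let $B=A+\partial T$ minimize $\M(A)+\lambda\M(T)$ among all decompositions into integral currents. Then, outside a relatively closed $\HH^{n-1}$-null subset of $U$, the support of $A$ is a real analytic submanifold whose mean curvature vector has length $\lambda$, and $T$ is regular along it.
\end{cor}

\begin{proof}
In $U$ we have $A=-\partial T$. After the dilation $x\mapsto\lambda x$, condition \eqref{M} holds with $\omega(s)=s$.
\end{proof}

\begin{cor}\label{thread}
Let $n\ge3$ and $L>0$. Let $T$ have least mass among the compactly supported integral $n$-currents with $\M(\partial T-B)\le L$. Suppose that the varifold of $\partial T$ is not stationary in $U$. Then the singular points of $\spt\partial T\cap U$ form a relatively closed $\HH^{n-1}$-null set.
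\end{cor}

\begin{proof}
Let $p\in U$ belong to the support of the first variation of $\partial T$, and let $\varepsilon>0$. There is a smooth field supported in $B_\varepsilon(p)\cap U$ whose flow, in time $s$, changes the mass of the thread by $s+O(s^2)$. It changes $\M(T)$ by $-\kappa s+O(s^2)$ for some $\kappa$. Small negative values of $s$ are admissible, so $\kappa\ge0$.

Put $U'=U\setminus\overline{B_\varepsilon(p)}$. Let $S$ have compact support in $U'$ and increase the mass of the thread by at most $d$, where $|d|\le d_0$ and $d_0$ is small. We compensate by flowing for a time $-d+O(d^2)$. This gives
\begin{equation}\label{multiplier}
\M(T)-\M(T+S)\le\kappa d+\Lambda d^2
\end{equation}
with $\Lambda$ independent of $S$.

We may assume that $T\ne0$ in $U'$. Take a point of $U'$ where $T$ has positive finite density, and let $-S$ be the restriction of $T$ to a ball of radius $\rho$ about it. By slicing, there are arbitrarily small $\rho$ for which $d=C\rho^{n-1}$ is admissible, while the left-hand side of \eqref{multiplier} is at least $c\rho^n$. Since $2(n-1)>n$, it follows that $\kappa>0$.

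Decrease $d_0$ so that $\kappa d+\Lambda d^2$ increases on $[-d_0,d_0]$. Extend this function by a constant to the left and by $+\infty$ to the right. After the dilation $x\mapsto x/\kappa$, inequality \eqref{multiplier} becomes \eqref{M} in the image of $U'$. It remains to apply Theorem~\ref{main} and to let $\varepsilon\to0$.
\end{proof}

\section{Concluding remarks and open problems}\label{sec5}

\textbf{1.} All pairs $Q\ge1$, $k\ge0$ occur in Theorem~\ref{main}. Let $\Gamma\subset\Pi$ be a sphere of radius $m$, let $\Sigma^+$ be its exterior in $\Pi$, and put $T=k\cu\Pi+Q\cu{\Sigma^+}$. Near a point of $\Gamma$, the translates of $\Gamma$ in the normal direction foliate $\Pi$. Their outer unit normal field $Y$ satisfies $\dv Y=1$. The form $\varphi=Y\lrcorner\,(dx_1\wedge\dots\wedge dx_n)$, extended independently of $z$, and its differential both have comass one. Moreover, $d\varphi$ equals $1$ on the tangent planes of $T$, and $-\varphi$ equals $1$ on those of $\partial T$. By Stokes' theorem, $T$ minimizes \eqref{model} in a small ball.

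\smallskip

\textbf{2.} Condition \eqref{M} entered Section~\ref{sec3} in only three ways: through the minimality of the film for its own boundary, through \eqref{EL}, and in Step~4 of the proof of Theorem~\ref{cone}. The last of these is what prevents the sheets of the film from leaving the thread in different directions.

\subsection*{Open problems}
We have not obtained a bound below $n-1$ for the Hausdorff dimension of the singular set. Since the thread has codimension two, the singularities of complex hypersurfaces suggest that the optimal bound is $n-3$.

\medskip

The ordering of sheets is essential in Lemma~\ref{white} and Theorem~\ref{hopf}. Our argument therefore does not cover films of higher codimension, where the boundary regularity is delicate even for a smooth prescribed boundary (see \cite{DDHM,FR}).

\medskip

Corollary~\ref{thread} leaves out stationary threads. For these the constraint degenerates, and the argument above produces no Lagrange multiplier.

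\end{document}
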